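# The optimal genus bound for homomorphisms between mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ and $Y$ be surfaces of finite type, of genus $g$ and $g'$. We prove that if $g\ge 1000$ and $g'\le (g-1)4^g$, then every non-trivial homomorphism $\mathrm{Map}(X)\to\mathrm{Map}(Y)$ is induced by a multi-embedding. Whenever $X$ is not closed, this fails for $g'=(g-1)4^g+1$. For all $g\ge 8$ we obtain the same conclusion in about one eighth of this range. The best previous bound, due to De Pool, was $g'\le 3\cdot 2^{g-3}$. It follows that, in the same ranges, non-constant holomorphic maps between moduli spaces are forgetful maps.

## 1. Introduction

Surfaces in this paper are connected, orientable and of finite type, and may have boundary and punctures. We write $\mathrm{Map}(X)$ for the pure mapping class group of $X$, whose elements preserve orientation and fix the boundary and the punctures pointwise. The right Dehn twist along a curve $a$ is $\delta_a$.

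### 1.1. The problem

Aramayona and Souto [AS] proved that every non-trivial homomorphism $\mathrm{Map}(X)\to\mathrm{Map}(Y)$ is induced by an embedding if $X$ has genus $g\ge 6$ and $Y$ has genus $g'\le 2g-1$, with $Y$ not closed in case of equality. Related results appear in [IM, HK, CL]. From genus $2g$ on, $Y$ has room for several copies of $X$, and one needs the following notion from [D].

**Definition.** A *multi-embedding* is a finite family of continuous injective maps $\iota_i:X\to Y$ with disjoint images. It *induces* $\phi:\mathrm{Map}(X)\to\mathrm{Map}(Y)$ if, for each homeomorphism $f$ compactly supported in the interior of $X$, the class $\phi([f])$ is represented by the map equal to $\iota_if\iota_i^{-1}$ on each $\iota_i(X)$ and to the identity elsewhere.

De Pool [D] showed that multi-embeddings induce all non-trivial homomorphisms when $g\ge4$ and $g'\le 3\cdot2^{g-3}$. He also observed, using a construction of Ivanov and McCarthy [IM], that this fails in genus $(g-1)4^g+1$. To my knowledge, the range between these two bounds has remained open.

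### 1.2. The theorem

For large $g$ we close the gap.

**Theorem 1.1.** *Let $X$ and $Y$ be surfaces of genus $g$ and $g'$, and assume that either*

1. *$g\ge 1000$ and $g'\le (g-1)4^g$, or*
2. *$g\ge 8$ and $g'\le (g-1)\,2^{g-2}(2^{g-1}-1)$.*

*Then every non-trivial homomorphism $\phi:\mathrm{Map}(X)\to\mathrm{Map}(Y)$ is induced by a multi-embedding.*

We recall the example showing that the bound in (1) is optimal.

**Example** ([IM], [D]). If $X$ is not closed, then $\mathrm{Map}(X)$ maps onto the mapping class group of a closed genus $g$ surface with one marked point $p$. Let $Y$ be the mod 2 homology cover of this closed surface, which has genus $(g-1)4^g+1$. Taking the lifts that fix a chosen preimage of $p$ gives a homomorphism $\phi:\mathrm{Map}(X)\to\mathrm{Map}(Y)$. If $a$ is non-separating, then $\phi(\delta_a)^2$ is the product of one twist along each component of the preimage of $a$. So $\phi(\delta_a)$ is not a multitwist, and no multi-embedding induces $\phi$.

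*Remark.* The bound in (2) is within a factor $8.1$ of the optimal one. For $g=8$ it is $56896$, where [D] gives $96$. The number $1000$ has not been optimized. We claim nothing new for $g\le7$, and we do not claim that (1) is optimal for closed $X$.

### 1.3. Applications

For closed $X$ the theorem takes a simpler form.

**Corollary 1.2.** *With $g,g'$ as in Theorem 1.1 and $X$ closed, every non-trivial homomorphism $\mathrm{Map}(X)\to\mathrm{Map}(Y)$ is induced by a homeomorphism.*

Write $\mathcal M_{g,r}$ for the moduli space of genus $g$ Riemann surfaces with $r$ labelled points, viewed as a complex orbifold.

**Corollary 1.3.** *With $g,g'$ as in Theorem 1.1, every non-constant holomorphic map $\mathcal M_{g,r}\to\mathcal M_{g',r'}$ is a forgetful map.*

This was known for $g'\le 2g-2$ [AAS] and for $g'\le3\cdot2^{g-3}$ [DS]. The covering construction above is holomorphic, so the bound in (1) is again optimal when $r\ge1$.

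### 1.4. Strategy of the proof of Theorem 1.1

By a theorem of De Pool, it is enough to show that twists are mapped to multitwists. This reduces to the following statement.

**Proposition 1.4.** *Let $X$ be compact with one boundary component and let $Y$ be closed, with genera $g$ and $g'\ge2$ as in Theorem 1.1. Then every homomorphism $\phi:\mathrm{Map}(X)\to\mathrm{Map}(Y)$ maps twists along non-separating curves to multitwists.*

By Bridson's theorem, $\phi(\delta_a)$ is a root of a multitwist, so it twists by rational amounts along certain curves. We study the set $F(a)$ of curves for which this amount is not an integer.

In Section 3 we show that large subsurface groups fix no curve of $F(a)$. In Section 4 we show that $F(a)\neq\emptyset$ unless $\phi(\delta_a)$ is a multitwist. These two facts already give case (2).

In Section 5 we extract a linear or quadratic function on mod 2 homology from the stabilizer of each curve in $F(a)$. In Section 6 we use the connectedness of $Y$ to show that one of these functions distinguishes the two sides of $a$. In Section 7 we deduce that the planar pieces cut out by such curves have at least six sides, as in the example. An Euler characteristic count then gives case (1).

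Several ideas are borrowed. The use of finite abelian groups, and of counting over $3g-3$ disjoint curves, comes from [AS]. The index bound of [BGP] was already applied to this problem in [D]. Other debts are noted where they occur.

## 2. Generalities

Our reference for standard facts is [FM]. If $A\subset X$ is a subsurface, we let $\mathrm{Map}(A)$ act through its image in $\mathrm{Map}(X)$, and we write $X\setminus A$ for the closure of the complement. The surface obtained by cutting $X$ along a curve $a$ is $X_a$, and its new boundary curves are $a^+$ and $a^-$. Two curves are *dual* if they meet exactly once. The identity counts as a multitwist.

### 2.1. Generators

Let $S$ be compact, of genus $h\ge2$, with $b\ge1$ boundary components. Then $\mathrm{Map}(S)$ is generated by the twists along a *Humphries system*. This consists of $2h+b$ non-separating curves which pairwise meet at most once and whose intersection graph is a tree; see [FM, §4.4] and [AS, Figure 1].

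If $h\ge3$, the group $\mathrm{Map}(S)$ is perfect. Hence, by the braid relation, a homomorphism under which the twists along two dual curves commute is trivial. If $h=2$, capping the boundary induces an isomorphism of abelianizations, so boundary twists lie in the commutator subgroup. See [Kor].

### 2.2. Twists and homomorphisms

**Theorem 2.1** (Bridson [B]; see [AS, Theorem 6.1]). *If $X$ has genus at least $3$, every homomorphism $\mathrm{Map}(X)\to\mathrm{Map}(Y)$ maps Dehn twists to roots of multitwists.*

**Theorem 2.2** (De Pool [D, Theorem 1.4]). *If $X$ has genus at least $3$ and $\phi:\mathrm{Map}(X)\to\mathrm{Map}(Y)$ maps twists along non-separating curves to non-trivial multitwists, then $\phi$ is induced by a multi-embedding.*

### 2.3. Finite quotients and torsion

Set $N(h)=2^{h-1}(2^h-1)$.

**Theorem 2.3.** *Let $S$ be compact, of genus $h\ge3$.*

1. (Berrick–Gebhardt–Paris [BGP].) *Every proper subgroup of $\mathrm{Map}(S)$ has index at least $N(h)$.*
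2. (Kielak–Pierro [KP].) *Every non-trivial finite quotient of $\mathrm{Map}(S)$ has order at least $|\mathrm{Sp}_{2h}(\mathbb F_2)|$.*

Note that $|\mathrm{Sp}_{2h}(\mathbb F_2)|>2^{h^2}$ and $|\mathrm{Sp}_6(\mathbb F_2)|=1451520$.

Finite groups of mapping classes of a hyperbolic surface are realized by isometries [Ke]. So such a group is cyclic if it fixes a puncture. Also, a class of finite order is trivial if it is trivial on an essential subsurface of negative Euler characteristic. On a closed surface of genus $g'\ge2$, a finite abelian group of mapping classes has order at most $4g'+4$ [M].

## 3. Twisting numbers

> **Standing assumptions for Sections 3–7.** The surface $X$ is compact, of genus $g\ge8$, with a single boundary curve $\partial$. The surface $Y$ is closed, of genus $2\le g'\le(g-1)4^g$. The group $\mathrm{Map}(X)$ acts on curves and subsurfaces of $Y$ through a homomorphism $\phi:\mathrm{Map}(X)\to\mathrm{Map}(Y)$.

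We fix a multicurve $P\subset X$. Draw the prism graph over a $(g-1)$-gon in the plane, and view $X$ as the boundary of a regular neighborhood of this graph in $\mathbb R^3$, with a small disk removed. Let $P$ consist of the $3g-3$ meridians of the edges. Then:

* **(P1)** Any two curves of $P$ have connected complement.
* **(P2)** Each $x\in P$ is the middle curve of a chain $d,x,e$ with connected complement, such that no other curve of $P$ meets both $d$ and $e$.

For (P2), let $d$ and $e$ run around the two faces adjacent to the edge of $x$.

### 3.1. Active pieces

A *piece* of $Y$ is a component of the complement of a multicurve, viewed as a punctured surface. A curve *cuts* a piece if it cannot be isotoped off it.

Let $H\subset\mathrm{Map}(Y)$ be a subgroup. A curve or piece is *$H$-periodic* if its $H$-orbit is finite. An $H$-periodic piece is *$H$-active* if the group induced on it by its stabilizer in $H$ contains two independent pseudo-Anosov classes.

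We use two facts from [I, MP]. A group of mapping classes with no periodic curve is virtually cyclic (possibly finite) or contains two independent pseudo-Anosov classes. The common centralizer of two such classes is finite.

**Lemma 3.1.**

1. *No $H$-periodic curve cuts an $H$-active piece.*
2. *The $H$-active pieces are pairwise disjoint and are permuted by the centralizer of $H$. The stabilizer of such a piece in the centralizer induces a finite group on it.*
3. *If $H'$ commutes with $H$, then $H'$-active pieces are disjoint from $H$-active pieces.*

*Proof.* A curve that cuts $W$ has infinite orbit under any class which is pseudo-Anosov on $W$. This gives (1). Two pieces are equal or disjoint if neither is cut by the boundary of the other. Together with (1) and the facts above, this gives (2). By (2), $H$-active pieces are $H'$-periodic, and vice versa. So an $H$-active piece and an $H'$-active piece are equal or disjoint, and the finiteness in (2) excludes equality. ∎

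For a subsurface $A\subset X$, we say *$A$-active* instead of $\phi(\mathrm{Map}(A))$-active.

### 3.2. Fractional curves

Let $a\subset X$ be non-separating. By Theorem 2.1, for some $n\ge1$ we can write
$$\phi(\delta_a)^n=\prod_{c\in\phi_*(a)}\delta_c^{\,n\,t_a(c)},$$
where $\phi_*(a)$ is a possibly empty multicurve and $t_a(c)\in\mathbb Q\setminus\{0\}$. These data do not depend on $n$, and they are preserved by the centralizer of $\phi(\delta_a)$. In particular, $\phi_*(a)$ and $\phi_*(a')$ do not cross if $a$ and $a'$ are disjoint. Put
$$F(a)=\{c\in\phi_*(a): t_a(c)\notin\mathbb Z\},\qquad \sigma_a=\phi(\delta_a)\prod_{c\in\phi_*(a)\setminus F(a)}\delta_c^{-t_a(c)} .$$
Both are equivariant under $\mathrm{Map}(X)$. Moreover:

* **(S1)** The class $\sigma_a$ commutes with everything that commutes with $\phi(\delta_a)$. Hence $\sigma_a$ and $\sigma_{a'}$ commute if $a$ and $a'$ are disjoint.
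* **(S2)** A power of $\sigma_a$ is a multitwist along $F(a)$.
* **(S3)** If $A$ is disjoint from $a$, then $\sigma_a$ and $\phi(\delta_a)$ induce the same mapping class on the union of the $A$-active pieces.

For (S3), note that $\mathrm{Map}(A)$ preserves $\phi_*(a)$, and apply Lemma 3.1(1).

### 3.3. Wings

A *wing* of $a$ is a subsurface of $X_a$ of genus $2$ with two boundary curves, one of which is $a^+$ or $a^-$. Every wing is disjoint from some wing on the other side of $a$.

**Lemma 3.2.** *Let $A$ be a wing of $a$ and let $c\in\phi_*(a)$. Exactly one side of $c$ lies in an $A$-active piece, denoted $W(c,A)$. If a subgroup $K\subset\mathrm{Map}(X)$ commutes with $\mathrm{Map}(A)$ and fixes $c$, then $K$ preserves the sides of $c$ and induces a finite cyclic group on $W(c,A)$.*

*Proof.* Let $H=\phi(\mathrm{Map}(A))$. Extend $\phi_*(a)$ to a maximal multicurve with $H$-periodic components, and let $W_1,W_2$ be the possibly equal pieces adjacent to $c$. Suppose that neither is active. By maximality, some subgroup $\Gamma\subset\mathrm{Map}(A)$ of finite index $m$ fixes all these curves with their sides and induces cyclic groups on $W_1$ and $W_2$.

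The group induced by $\Gamma$ on $U=W_1\cup c\cup W_2$ lies in a group generated by $\delta_c$ and by one class supported in each of these pieces. It is therefore abelian. The non-trivial powers of $\delta_a$ in $\Gamma$ have infinite order on $U$, since $t_a(c)\ne0$.

On the other hand, $\delta_a$ is central in $\mathrm{Map}(A)$, so the transfer $\mathrm{Map}(A)\to\Gamma^{\rm ab}$ sends it to the class of $\delta_a^m$. This class is trivial, because $\delta_a$ lies in the commutator subgroup of $\mathrm{Map}(A)$. (The vanishing of twists in such abelianizations is due to Bridson [B] and Putman [P].) This contradiction shows that some side of $c$ lies in an $A$-active piece.

The same holds for a wing disjoint from $A$. By Lemma 3.1(3), each of the two wings occupies exactly one side of $c$. The assertion about $K$ now follows from Lemma 3.1(2), since $K$ fixes a puncture of $W(c,A)$. ∎

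**Corollary 3.3.** *If $a,a'$ are disjoint and have connected complement, then $\phi_*(a)$ and $\phi_*(a')$ have no common component. Consequently*
$$(g-1)\,|F(a)|\le g'-1. \tag{3.1}$$

*Proof.* The complement of $a\cup a'$ has genus at least $6$. So it contains three disjoint wings, two of $a$ and one of $a'$. By Lemmas 3.1(3) and 3.2, a common component would need three sides. By (P1), the union of the $F(x)$ for $x\in P$ is thus a multicurve with $(3g-3)|F(a)|$ components. This number is at most $3g'-3$. ∎

**Lemma 3.4.** *Let $R\subset X_a$ be a connected subsurface of genus at least $4$ containing $a^+$ and $a^-$. Then $\mathrm{Map}(R)$ fixes no curve of $F(a)$.*

*Proof.* Suppose that it fixes $c\in\phi_*(a)$, and take disjoint wings $A^+,A^-\subset R$ of $a$. By Lemma 3.2, $\mathrm{Map}(A^-)$ induces a cyclic group on $W(c,A^+)$. As $\delta_a$ lies in the commutator subgroup of $\mathrm{Map}(A^-)$, it is trivial on $W(c,A^+)$. Likewise it is trivial on $W(c,A^-)$. These pieces lie on opposite sides of $c$. So on their union along $c$, the class $\phi(\delta_a)$ is an integer power of $\delta_c$. Hence $t_a(c)\in\mathbb Z$. ∎

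## 4. Finding fractional curves

**Proposition 4.1.** *If $F(a)=\emptyset$, then $\phi(\delta_a)$ is a multitwist.*

*Proof.* The classes $\sigma_x$ are all conjugate, and we must show that they are trivial. By (S1) and (S2), those with $x\in P$ generate a finite abelian group. Since $g\geq 8$, its order is at most
$$4g'+4\le4(g-1)4^g+4<2^{3g-3}.$$
Adjoining the generators one at a time, we see that some $\sigma_x$ lies in the group generated by the others.

Take $d,x,e$ as in (P2). We can write $\sigma_x=uv$, where $u$ is a product of classes $\sigma_y$ with $y$ disjoint from $e$, and $v$ is a product of classes $\sigma_y$ with $y$ disjoint from $d$. Hence
$$\sigma_x\phi(\delta_d)\sigma_x^{-1}=u\,\phi(\delta_d)\,u^{-1}\quad\text{commutes with }\phi(\delta_e). \tag{4.1}$$
Note that $\delta_x\delta_d\delta_x^{-1}$ is the twist along a curve dual to $e$. If $\phi_*(x)=\emptyset$, then $\sigma_x=\phi(\delta_x)$, and (4.1) shows that $\phi$ is trivial.

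Otherwise, choose a genus $3$ subsurface $B\supset d\cup x\cup e$ with connected boundary. In its complement choose a non-separating curve and a wing $A$ of that curve. The union $\mathcal W$ of the $A$-active pieces is non-empty by Lemma 3.2, and $\mathrm{Map}(B)$ acts on it by mapping classes. By (S3) and (4.1), two dual twists commute in this action, so the action is trivial. By (S3) again, $\sigma_x$ is trivial on $\mathcal W$. Having finite order, it is trivial. ∎

*Proof of Proposition 1.4 in case (2).* If $\phi(\delta_a)$ is not a multitwist, then $F(a)\neq\emptyset$. Lemma 3.4 and Theorem 2.3(1) give $|F(a)|\ge N(g-1)$. By (3.1) we get $g'>(g-1)N(g-1)$, contrary to the hypothesis. ∎

## 5. Labels

In this section $S$ is a compact surface of genus $h\ge2$ with $b\ge1$ boundary components. Homology has coefficients in $\mathbb F_2$, and $\langle\cdot,\cdot\rangle$ is the intersection form.

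### 5.1. Functions on curves

A *label* on $S$ is a function $\ell$ from the non-separating curves of $S$ to $\mathbb F_2$ such that
$$\ell(\delta_d^{\pm1}(e))=\ell(d)+\ell(e)\quad\text{whenever $d$ and $e$ are dual.}$$
Labels form a vector space, on which $\mathrm{Map}(S)$ acts by $(f\ell)(e)=\ell(f^{-1}e)$. They are mod 2 winding number functions, and the next lemma is a version of a known description of these; compare [HJ].

**Lemma 5.1.** *The labels are exactly the functions $\ell(e)=\varepsilon+q([e])$, where $\varepsilon\in\mathbb F_2$ and $q:H_1(S)\to\mathbb F_2$ satisfies $q(u+v)=q(u)+q(v)+\varepsilon\langle u,v\rangle$.*

*Proof.* These functions are labels. The sum of the values on three non-separating curves bounding a pair of pants is $\varepsilon$, so $\ell$ determines $\varepsilon$, and then $q$. This gives $2^{2h+b}$ distinct labels.

The space of labels vanishing on a Humphries system is invariant under the twists along that system, and hence under $\mathrm{Map}(S)$. It is therefore zero. So there are at most $2^{2h+b}$ labels. ∎

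We use the formula $\ell=\varepsilon+q$ to extend $\ell$ to all simple closed curves, including boundary curves. For any curve $d$, and any band sum $x\#y$ of disjoint curves $x,y$, we have
$$\delta_d\,\ell=\ell+\ell(d)\langle d,\cdot\rangle,\qquad \ell(x\#y)=\ell(x)+\ell(y)+\varepsilon. \tag{5.1}$$

### 5.2. Labels from small actions

A *block* is a subsurface in the interior of $S$ with positive genus and connected boundary.

**Proposition 5.2.** *Let $h\ge999$, and let $\mathrm{Map}(S)$ act on a set $\Omega$ with $|\Omega|\le4^{h+1}$. Assume that $\mathrm{Map}(S\setminus A)$ fixes no point of $\Omega$ whenever $A$ is a disjoint union of blocks of total genus at most $10$. Then each $\omega\in\Omega$ determines a non-zero label $\ell_\omega$ such that, for every genus $3$ block $A$ and every non-separating curve $e\subset A$,*
$$\ell_\omega(e)=0\iff\delta_e\omega\in\mathrm{Map}(S\setminus A)\,\omega. \tag{5.2}$$

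*Proof.* For a block $A$, let $\Lambda_A$ be the set of $\mathrm{Map}(S\setminus A)$-orbits in $\Omega$. The group $\mathrm{Map}(A)$ acts on $\Lambda_A$.

**Claim 1.** *If $A$ is a disjoint union of blocks of total genus $k\le10$, then every orbit in $\Omega$ of the product of their mapping class groups has fewer than $9\cdot4^k$ points.*

Let $O$ be such an orbit. Suppose that $\mathrm{Map}(S\setminus A)$ preserves $O$. Its image in the symmetric group of $O$ commutes with a transitive group, so it acts freely. It is non-trivial by hypothesis. Theorem 2.3(2) then gives $|O|>2^{(h-k)^2}>|\Omega|$, which is absurd. So by Theorem 2.3(1), $O$ has at least $N(h-k)$ disjoint translates, and $|O|\le4^{h+1}/N(h-k)<9\cdot4^k$.

**Claim 2.** *If $A$ is a genus $3$ block and $T\subset A$ is a one-holed torus, then the orbits of $\mathrm{Map}(T)$ in $\Lambda_A$ have at most four points.*

Suppose not. Choose disjoint one-holed tori $T_1,\dots,T_h$ in $S$. For $i\le h-2$, choose a genus $3$ block $A_i$ that contains $T_i,T_{h-1},T_h$ and misses the other tori. Let $\Omega_i$ be the set of points whose image in $\Lambda_{A_i}$ has a $\mathrm{Map}(T_i)$-orbit of size at least $5$.

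Each pair $(A_i,T_i)$ is a translate of $(A,T)$. So $\Omega_i$ contains at least five $\mathrm{Map}(S\setminus A_i)$-orbits, each with at least $N(h-3)$ points. Therefore
$$\sum_i|\Omega_i|\ \ge\ 5(h-2)N(h-3)=\frac{5(h-2)}{512}\,(1-2^{3-h})\,4^{h+1}>9\,|\Omega| .$$
Some point $\omega$ thus lies in ten of the sets $\Omega_i$. For distinct $i,j\le h-2$, the group $\mathrm{Map}(T_j)$ acts trivially on $\Lambda_{A_i}$. So the orbit of $\omega$ under the product of the ten corresponding torus groups has at least $5^{10}$ points. As $5^{10}>9\cdot4^{10}$, this contradicts Claim 1.

**Claim 3.** *If $d,e$ are dual curves in a genus $3$ block $A$, then each orbit of $\langle\delta_d,\delta_e\rangle$ in $\Lambda_A$ is either a point, or three points on which $\delta_d$ and $\delta_e$ act as distinct transpositions.*

The argument resembles [BGP, Lemmas 1.3–1.5]. On an orbit $O$ the two twists are conjugate, and they are equal if they commute. Since $|O|\le4$, they cannot be double transpositions. So each acts as a single $n$-cycle, possibly with fixed points, for the same $n$.

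Take a Humphries system of $A$ containing $d$ and $e$. In each unwanted case we find a set of at most four points on which $\mathrm{Map}(A)$ acts non-trivially. This is impossible, because $\mathrm{Map}(A)$ is perfect. We identify cycles with their supports.

*Case $n=4$.* A $4$-cycle of a twist is also a $4$-cycle of every dual twist. Moving along the Humphries tree, we see that $O$ is invariant.

*Case $n=3$.* Let $Z$ be a $3$-cycle of $\delta_d$, let $d'$ be a curve of the system disjoint from $d$, and let $x$ be dual to both. There is a $3$-cycle $Z_x$ of $\delta_x$ with $|Z\cap Z_x|\ge2$, and $\delta_d$ fixes $Z_x\setminus Z$. Likewise there is a $3$-cycle $Z'$ of $\delta_{d'}$ with $|Z'\cap Z_x|\ge2$. Thus $Z'$ meets $Z$.

Since $\delta_d$ commutes with $\delta_{d'}$, it moves every point of $Z'$. Hence $Z'\cap Z_x\subset Z$, and $|Z\cap Z'|\ge2$. As $\delta_{d'}$ permutes the cycles of $\delta_d$, it preserves $Z$, and so $Z'=Z$. The disjointness graph of the system is connected, so $Z$ is invariant.

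*Case $n=2=|O|$.* Let $d'$ be dual to $e$ and disjoint from $d$. Then $\delta_{d'}$ moves a point of $O$. It commutes with $\delta_d$, so it moves both points. It acts as a single transposition on the $\langle\delta_e,\delta_{d'}\rangle$-orbit containing $O$, so it exchanges them. Moving along the tree, we see that $O$ is invariant. This proves Claim 3.

Now let $A$ be a block of genus $2$ or $3$. For non-separating $e\subset A$, set $\ell^A_\omega(e)=1$ if $\delta_e$ moves the image of $\omega$ in $\Lambda_A$, and $\ell^A_\omega(e)=0$ otherwise. If $A'\subset A$ have genus $2$ and $3$, then $\Lambda_{A'}$ is a $\mathrm{Map}(A')$-equivariant quotient of $\Lambda_A$. So Claim 3 also holds in genus $2$. Each of three points is moved by exactly two of the three transpositions. Hence $\ell^A_\omega$ is a label on $A$.

**Claim 4.** *If $A'\subset A$ are blocks of genus $2$ and $3$, then $\ell^{A'}_\omega$ is the restriction of $\ell^A_\omega$.*

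Call the restriction $\ell$. Then $\ell^{A'}_\omega$ vanishes wherever $\ell$ does. By Lemma 5.1, a non-zero label on $A'$ takes the value $1$ on exactly $5$, $8$ or $9$ of the fifteen non-zero homology classes. None of these numbers is a sum of two of them. So the claim can fail only if $\ell^{A'}_\omega=0\ne\ell$.

In that case $\mathrm{Map}(A')$ preserves the $\mathrm{Map}(S\setminus A')$-orbit of $\omega$. The stabilizer of $\omega$ in $\mathrm{Map}(A')$ is then the kernel of the action on this orbit, so it is normal. It fixes $\ell$, and hence all translates of $\ell$. The group $\mathrm{Sp}_4(\mathbb F_2)\cong\mathfrak S_6$ acts faithfully on each of its three orbits of non-zero labels, which have sizes $6$, $10$ and $15$. So the $\mathrm{Map}(A')$-orbit of $\omega$ has at least $720$ points, contradicting Claim 1.

**Claim 5.** *The value $\ell^A_\omega(e)$ does not depend on the genus $3$ block $A\supset e$.*

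Choose a genus $2$ block $A'$ with $e\subset A'\subset A$. The function $\omega\mapsto\ell^A_\omega(e)$ is invariant under $\mathrm{Map}(A_e)$, which commutes with $\delta_e$. By Claim 4, it is also invariant under $\mathrm{Map}(S\setminus A')$.

These two groups generate $\mathrm{Map}(S_e)$. To see this, cap $e^+$ with a disk. By the Birman exact sequence, the kernel is generated by $\delta_{e^+}$ and by pushes of the disk along generators of the fundamental group. Pushes along loops in $A_e$ lie in $\mathrm{Map}(A_e)$. Conjugating the push along a non-separating simple loop of $A\setminus A'$ by $\mathrm{Map}(S\setminus A')$ gives pushes along generators of $\pi_1(S\setminus A')$. So the kernel lies in the subgroup generated by the two groups. The same argument then applies to $e^-$. After both cappings, $A'$ and $A$ are blocks of genus $1$ and $2$, and there is a Humphries system each of whose curves lies in $A$ or misses $A'$.

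Thus for $f\in\mathrm{Map}(S_e)$ we have $\ell^{fA}_{f\omega}(e)=\ell^A_\omega(e)=\ell^A_{f\omega}(e)$. Since $\mathrm{Map}(S_e)$ is transitive on the genus $3$ blocks containing $e$, Claim 5 follows.

Every dual pair lies in a genus $3$ block, so (5.2) defines a label $\ell_\omega$ on $S$. Suppose that $\ell_\omega=0$, and let $A$ be any genus $3$ block. Then $\mathrm{Map}(A)$ preserves the $\mathrm{Map}(S\setminus A)$-orbit of $\omega$. As before, the stabilizer of $\omega$ in $\mathrm{Map}(A)$ is normal. Its index is less than $576$ by Claim 1, so it is all of $\mathrm{Map}(A)$ by Theorem 2.3(2). Hence every non-separating twist fixes $\omega$, contrary to the hypothesis. ∎

## 6. Finding an odd label

> **Additional standing assumptions for Sections 6 and 7.** We have $g\ge1000$, and $\phi(\delta_a)$ is not a multitwist.

By Proposition 4.1 and (3.1),
$$0<|F(a)|<4^g. \tag{6.1}$$
By Lemma 3.4, we can apply Proposition 5.2 with $S=X_a$ and $\Omega=F(a)$. So each $c\in F(a)$ has a non-zero label $\ell_c$ on $X_a$. By (5.2), $\ell_{fc}(fe)=\ell_c(e)$ for every $f\in\mathrm{Map}(X)$.

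Call a label $\ell$ on $X_a$ *odd* if $\ell(a^+)\ne\ell(a^-)$. We will show that an odd label occurs, after two lemmas.

**Lemma 6.1.** *At most eight curves of $F(a)$ have the same label. If $R$ is as in Lemma 3.4, then each $\ell_c$ takes both values on the non-separating curves of $R$.*

*Proof.* By (5.1), $\mathrm{Map}(X_a)$ fixes no non-zero label. So the orbit of $\ell_c$ has at least $N(g-1)$ elements. The first assertion follows because $4^g/N(g-1)<9$.

By definition, a label vanishes on some non-separating curve in every one-holed torus. If $\ell_c$ vanished on all non-separating curves of $R$, then $\mathrm{Map}(R)$ would fix $\ell_c$. By the first assertion and Theorem 2.3(1), it would fix $c$. This contradicts Lemma 3.4. ∎

**Lemma 6.2.** *Let $a,e,e'$ be disjoint curves with connected complement, and let $c\in F(a)$ satisfy $\ell_c(e)=\ell_c(e')=0$. Then $\sigma_e\sigma_{e'}^{-1}$ preserves the component $Z$ of $Y\setminus(F(e)\cup F(e'))$ containing $c$, and is trivial on it.*

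*Proof.* We first build a chain $x_1,\dots,x_9$ in $X_a$ with connected complement, with $x_1=e$ and $x_3=e'$, and with $\ell_c(x_i)=0$ for all $i$. We choose $x_2,x_4,\dots,x_9$ in turn.

At each step, take a curve $x$ with the required intersections, such that the enlarged configuration has connected complement $R$ in $X_a$. By Lemma 6.1, some non-separating curve $y$ of $R$ has $\ell_c(y)=\ell_c(x)+\varepsilon$, where $\ell_c=\varepsilon+q$. Replace $x$ by its band sum with $y$ along an arc in $R$. The new curve has the same intersections, and its label is $0$ by (5.1). The complement is still connected, since the curves remain homologically independent after capping the boundary of $X_a$.

The chain gives a homomorphism from the braid group $B_{10}$ to $\mathrm{Map}(X_a)$. Its image fixes $\ell_c$, so it permutes the at most eight curves with this label. Non-cyclic quotients of $B_{10}$ have order at least $10!$ [Kol]. So the image $K$ of the commutator subgroup of $B_{10}$ fixes $c$. The group $K$ is perfect [GL] and contains $\delta_e\delta_{e'}^{-1}$.

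Take a wing $A$ of $a$ disjoint from the chain. By Lemma 3.2, the perfect group $K$ acts trivially on $W(c,A)\subset Z$. By (S3), so does $\sigma_e\sigma_{e'}^{-1}$. This class therefore preserves $Z$, and it has finite order on $Z$ by (S1) and (S2). Hence it is trivial on $Z$. ∎

**Proposition 6.3.** *Some curve of $F(a)$ has an odd label.*

*Proof.* Suppose not. Choose a multicurve $\eta\subset X$ with ten components whose dual graph is the complete graph $K_5$, and such that four of the five complementary components are four-holed spheres. Any three curves of $\eta$ have connected complement. Write $F(\eta)$ for the union of the sets $F(a)$ with $a\in\eta$. This union is disjoint by Corollary 3.3.

For $a\in\eta$ and $c\in F(a)$, define $z_c:\eta\to\mathbb F_2$ by evaluating $\ell_c$. The value at $a$ is unambiguous because $\ell_c$ is not odd. By Lemma 5.1, the values of a label on the boundary of a four-holed sphere sum to zero. So $z_c$ sums to zero at four vertices of $K_5$, and hence at the fifth. That is, $z_c$ is a mod 2 cycle in $K_5$.

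**Claim.** *Suppose that $c\in F(a)$ and $c'\in F(a')$ are adjacent to a common component of $Y\setminus F(\eta)$, and that $z_c$ has at least four zeros. Then $z_{c'}=z_c$.*

There are at least two zeros of $z_c$ outside $\{a,a'\}$. Let $e,e'$ be any two of them. By Lemma 6.2, $\sigma_e\sigma_{e'}^{-1}$ fixes $c'$. So does $\delta_e\delta_{e'}^{-1}$, because $c'$ crosses neither $\phi_*(e)$ nor $\phi_*(e')$. By (5.1),
$$\ell_{c'}(e)\langle e,\cdot\rangle+\ell_{c'}(e')\langle e',\cdot\rangle=0\quad\text{on }H_1(X_{a'}).$$
The two functionals are independent, since $a'\cup e\cup e'$ does not separate. Thus $e$ and $e'$ are zeros of $z_{c'}$.

We may now exchange the roles of $c$ and $c'$, and conclude that $z_c$ and $z_{c'}$ agree outside $\{a,a'\}$. A cycle in $K_5$ supported on at most two edges is zero. This proves the claim.

Choose $a,e_1,\dots,e_4\in\eta$ with connected complement, and any $c\in F(a)$. The label $\ell_c$ vanishes on a non-separating curve in each of four disjoint one-holed tori. Some element of $\mathrm{Map}(X_a)$ carries these curves to $e_1,\dots,e_4$. Hence there is $c_0\in F(a)$ with $z_{c_0}(e_i)=0$ for all $i$. Similarly, since $\ell_c\ne0$, there is $c_1\in F(a)$ with $z_{c_1}(e_1)=1$. But $Y$ is connected, so repeated use of the claim gives $z_{c_1}=z_{c_0}$, a contradiction. ∎

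## 7. Proof of Proposition 1.4

Let $E(a)\subset F(a)$ be the set of curves with odd label. In $H_1(X_a)$ we have $[\partial]=[a^+]+[a^-]$. So an odd label $\ell=\varepsilon+q$ has $q([\partial])=1$, and
$$\ell(d\#\partial)=\ell(d)+1,\qquad\langle d\#\partial,\cdot\rangle=\langle d,\cdot\rangle. \tag{7.1}$$

**Lemma 7.1.** *We have $|E(a)|\ge4^g/2$. Distinct curves of $E(a)$ have distinct labels, and the constant $\varepsilon$ of these labels depends neither on the curve nor on $a$.*

*Proof.* Let $\ell$ be odd and let $d\subset X_a$ be non-separating. By (5.1) and (7.1), one of $\delta_d$ and $\delta_{d\#\partial}$ sends $\ell$ to $\ell+\langle d,\cdot\rangle$. So the $\mathrm{Map}(X_a)$-orbit of $\ell$ has at least $4^{g-1}$ elements, all with the same value on $a^+$.

A mapping class which fixes $a$ and exchanges its sides changes that value. So the orbit of $\ell$ under the stabilizer of $a$ has at least $4^g/2$ elements. By (6.1) and Proposition 6.3, $E(a)$ is a single orbit of this stabilizer, and $c\mapsto\ell_c$ is injective on it. The last assertion follows from equivariance. ∎

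For $\xi\subset P$, let $E(\xi)$ be the union of the sets $E(a)$ with $a\in\xi$. By Corollary 3.3, this union is disjoint and is a multicurve.

**Lemma 7.2.** *Every component $Z$ of $Y\setminus E(P)$ of genus zero has at least six punctures.*

*Proof.* Let $\xi$ be the set of those $a\in P$ for which $E(a)$ contains a boundary curve of $Z$. Then $Z$ is also a component of $Y\setminus E(\xi)$. We will use the following observation.

> $(\star)$ Let $a'\in\xi$, and let $c'\in E(a')$ be a boundary curve of $Z$. Suppose that a curve $d$ does not cross $\xi$, that $d$ can be isotoped off some wing of $a'$, and that $\delta_d$ fixes $\ell_{c'}$. Then $\delta_d$ preserves $Z$.

Indeed, $\delta_d$ preserves $E(\xi)$. It fixes $c'$ by Lemma 7.1, and it preserves the sides of $c'$ by Lemma 3.2.

*Case 1: $|\xi|\ge3$.* It suffices to show that, for each $a\in\xi$, at least two boundary curves of $Z$ lie in $E(a)$. Let $c\in E(a)$ be one. Since $X_a$ is connected, some $a'\in\xi\setminus\{a\}$ is joined to $\partial$ by an arc whose interior misses $\xi$. Form $a'\#\partial$ along this arc.

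By (7.1), one curve $d\in\{a',a'\#\partial\}$ has $\ell_c(d)=1$. In $X_{a'}$, the curve $d$ is boundary parallel or cuts off a pair of pants. So it misses a wing of $a'$, and $\delta_d$ fixes every label on $X_{a'}$. By $(\star)$, $\delta_d$ preserves $Z$. However, $\delta_d$ changes $\ell_c$ by $\langle a',\cdot\rangle$, which is non-zero on $H_1(X_a)$ by (P1). Thus $\delta_d(c)$ is a second boundary curve of $Z$ in $E(a)$.

*Case 2: $|\xi|\le2$.* Now $X$ cut along $\xi$ is a connected surface $X_\xi$. As $Z$ has at least three punctures, it has distinct boundary curves $c\in E(a)$ and $c'\in E(a')$ with $\xi=\{a,a'\}$.

By Lemma 7.1, $\lambda=\ell_c+\ell_{c'}$ is a linear functional on $H_1(X_\xi)$. It is non-zero. For $a=a'$, this follows from Lemma 7.1. For $a\ne a'$, it holds because $\ell_c$ distinguishes $a^+$ from $a^-$ and $\ell_{c'}$ does not.

So $\lambda=1$ on half of $H_1(X_\xi)$. Every class outside the radical of the intersection form is represented by a non-separating curve, and $X_\xi$ has genus at least $g-2$. Hence there are six non-separating curves $d\subset X_\xi$ with $\lambda(d)=1$ and with pairwise distinct functionals $\langle d,\cdot\rangle$.

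Replacing $d$ by $d\#\partial$ if necessary, we may assume by (7.1) that $\ell_{c'}(d)=0$ and $\ell_c(d)=1$. Each $d$ is non-separating in $X_{a'}$, so it misses a wing of $a'$. By $(\star)$, the six curves $\delta_d(c)$ are boundary curves of $Z$. Their labels $\ell_c+\langle d,\cdot\rangle$ are distinct. ∎

*Proof of Proposition 1.4 in case (1).* Suppose that $\phi(\delta_a)$ is not a multitwist. Let $Z$ be a component of $Y\setminus E(P)$, with $s(Z)$ punctures. If $Z$ has positive genus, then $|\chi(Z)|\ge s(Z)$. Otherwise Lemma 7.2 gives $|\chi(Z)|=s(Z)-2\ge\frac23s(Z)$. Summing over $Z$ and using Lemma 7.1, we get
$$2g'-2\ \ge\ \frac23\cdot2\,|E(P)|\ \ge\ \frac43\,(3g-3)\,\frac{4^g}{2}=(2g-2)\,4^g .$$
Thus $g'\ge(g-1)4^g+1$, contrary to the hypothesis. ∎

## 8. Proof of Theorem 1.1

It remains to allow boundary and punctures in the target. Let $\bar Y$ be the closed surface obtained from $Y$ by filling them all in.

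**Lemma 8.1.** *Let $Y$ have genus at least $2$, and let $f\in\mathrm{Map}(Y)$ be a root of a multitwist. If its image $\bar f\in\mathrm{Map}(\bar Y)$ is a multitwist, then so is $f$.*

*Proof.* Replacing boundary components by punctures kills only boundary multitwists. So we may assume that $\partial Y=\emptyset$. Let $\eta$ be the support of a multitwist power of $f$. Let $\bar\eta\subset\bar Y$ consist of the isotopy classes of those components of $\eta$ that remain essential. The multitwist $\bar f$ has the same support as its powers, so it is supported in $\bar\eta$.

A component of $\eta$ that bounds a disk in $\bar Y$ is determined, among the components of $\eta$, by the punctures it encloses. So $f$ fixes it together with its sides. The components parallel in $\bar Y$ to a given curve of $\bar\eta$ are linearly ordered. The class $f$ preserves this order, because $\bar f$ preserves the sides of that curve. Thus $f$ fixes every component of $\eta$ with its sides.

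On each component $Z$ of $Y\setminus\eta$, therefore, $f$ induces a class of finite order fixing all punctures. If $Z$ is planar, this class is trivial, since a Möbius transformation with three fixed points is the identity. Otherwise, filling in some punctures of $Z$ gives a component of $\bar Y\setminus\bar\eta$. There the class becomes trivial. A periodic homeomorphism of a hyperbolic surface which is isotopic to the identity is the identity, so the class is already trivial on $Z$. Hence $f$ is a multitwist along $\eta$. ∎

*Proof of Theorem 1.1.* Since $\phi$ is non-trivial and $g\geq 3$, we have $g'\ge g$ by [AS, Proposition 1.8]. Choose a compact subsurface $X_0\subset X$ of genus $g$ with one boundary component, and a non-separating curve $a\subset X_0$. Apply Proposition 1.4 to the composition
$$\mathrm{Map}(X_0)\to\mathrm{Map}(X)\xrightarrow{\ \phi\ }\mathrm{Map}(Y)\to\mathrm{Map}(\bar Y).$$
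By Theorem 2.1 and Lemma 8.1, $\phi(\delta_a)$ is a multitwist. It is non-trivial, because the conjugates of $\delta_a$ generate $\mathrm{Map}(X)$. Theorem 2.2 completes the proof. ∎

## 9. Consequences of Theorem 1.1

*Proof of Corollary 1.2.* A continuous injection of a closed surface into a connected surface is a homeomorphism. So the multi-embedding given by Theorem 1.1 consists of a single homeomorphism. ∎

*Proof of Corollary 1.3.* We follow [DS]. By [DS, Theorem 1.2], a non-constant holomorphic map from an irreducible quasi-projective variety or orbifold to moduli space induces a homomorphism whose image preserves no multicurve. In particular, the homomorphism $\phi$ induced by our map is non-trivial. By Theorem 1.1, it is induced by a multi-embedding.

The image of a small loop around a puncture under any of the embeddings is invariant under the image of $\phi$. So it bounds a disk with at most one puncture. Hence there is only one embedding, and $\phi$ is given by filling in punctures and applying a homeomorphism.

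This homeomorphism preserves orientation. Indeed, by stable reduction, the monodromy of a holomorphic family over a punctured disk has a power which is a product of right twists along disjoint curves. Applying this to the image of a family with monodromy $\delta_a$ shows that $\phi(\delta_a)$ is not a left twist.

Since Teichmüller space is contractible, our map is therefore homotopic to a forgetful map. Homotopic non-constant holomorphic maps between moduli spaces are equal [AS, Proposition 1.5]. ∎
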